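\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\Te}{\mathcal T_{\mathbf e}}
\newcommand{\tw}{\operatorname{tw}}
\title{\textbf{The CRT is the scaling limit of random graphs\\ without a large complete minor}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large $t$, we prove that a uniform connected graph with $n$ labelled vertices and no $K_t$ minor, with distances divided by $\sqrt n$, converges to a multiple of the Brownian Continuum Random Tree. We also prove that the number of $K_t$-minor-free graphs is asymptotic to $g\,n^{-5/2}\gamma^n n!$. Thus these classes are subcritical, although they contain all planar graphs. The proof uses no exact enumeration. It shows that the surface-like parts of a $K_t$-minor-free graph carry less entropy than chains of cliques, and it applies to many other minor-closed classes that are stable under clique sums.
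\end{abstract}

\section{Introduction}

A \emph{minor} of a graph is obtained from one of its subgraphs by contracting edges. Fix $t\ge3$, and let $\mathsf C_n$ be uniformly distributed among the connected simple graphs on $\{1,\dots,n\}$ that do not have the complete graph $K_t$ as a minor. We regard $\mathsf C_n$ as a metric space for the graph distance.

For $t=3$ this is a uniform tree, whose scaling limit is Aldous' Continuum Random Tree (CRT) \cite{Ald}. Curien, Haas and Kortchemski \cite{CHK} obtained the same limit for random dissections of polygons, and asked for an extension to the so-called subcritical classes of graphs. Panagiotou, Stufler and Weller \cite{PSW} provided this extension. It covers series-parallel graphs \cite{BGKN}, which is the case $t=4$. The remaining difficulty is to decide which classes are subcritical. Planar graphs are not: their number has the polynomial correction $n^{-7/2}$ \cite{GN} and their typical diameter is $n^{1/4+o(1)}$ \cite{CFGN}.

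These results rest on exact decompositions, as do those on chordal graphs of bounded tree-width \cite{CDNR,CS}. No such decomposition of $K_t$-minor-free graphs is known for $t\ge6$. Their number is known to be $(\gamma+o(1))^nn!$ for some $\gamma$ \cite{NSTW,McD}, and the block tree of $\mathsf C_n$ has diameter $O(\sqrt{n\log n})$ with high probability \cite{MS}. To our knowledge, neither the counting exponent nor the order of the diameter has been determined for any $t\ge6$.

Noy \cite{Noy} conjectured that an addable minor-closed class containing all planar graphs is never subcritical. Georgakopoulos and Wagner \cite{GW} refuted this by adding to the planar blocks a more numerous family of blocks that can be counted explicitly. We show that the $K_t$-minor-free graphs themselves are subcritical when $t$ is large.

\bigskip
\noindent\textbf{Blocks.}\quad Given a class $\G$ of graphs, let $\B$ be its set of blocks, that is, its $2$-connected members and the single edge. Let $n!\,b_n$ be the number of blocks on $\{1,\dots,n\}$. Put $B(x)=\sum_n b_nx^n$ and let $R$ be the radius of convergence of $B$. A class in which membership is determined by the blocks is \emph{subcritical} if $yB''(y)=1$ for some $y\in(0,R)$. We write $\Te$ for the CRT coded by a normalized Brownian excursion.

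\begin{theorem}\label{thm:main}
There is an integer $t_0$ such that, for every $t\ge t_0$, the class of $K_t$-minor-free graphs is subcritical. Set $\sigma^2=1+y^2B'''(y)$ and
\[
c_{\rm tree}=\frac2\sigma,\qquad c_{\rm geo}=\sum_{G\in\B}\frac{y^{|G|-1}}{|G|!}\sum_{u,v\in V(G)}\mathrm d_G(u,v).
\]
Then, for the Gromov--Hausdorff topology,
\[
\frac1{\sqrt n}\cdot\mathsf C_n\quad\xrightarrow[n\to\infty]{(d)}\quad c_{\rm tree}\,c_{\rm geo}\cdot\Te .
\]
The number of $K_t$-minor-free graphs on $\{1,\dots,n\}$ is asymptotic to $g\,n^{-5/2}\gamma^nn!$, where $\gamma=e^{B'(y)}/y$ and $g>0$.
\end{theorem}

The value of $t_0$ given by the proof is very large, and the cases $5\le t<t_0$ are not settled here.

\bigskip
\noindent\textbf{Classes stable under clique sums.}\quad We say that a minor-closed class $\G$ satisfies $(\mathrm H_k)$ if:
\begin{itemize}
\item[(a)] $K_{k+1}\in\G$;
\item[(b)] $G_1\cup G_2\in\G$ whenever $G_1,G_2\in\G$ and $G_1\cap G_2$ is a complete graph with at most $k$ vertices;
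\item[(c)] some graph outside $\G$ can be made planar by deleting $k-2$ vertices.
\end{itemize}

\begin{theorem}\label{thm:gen}
There is an absolute constant $k_0$ such that $B''(R)=\infty$ for every minor-closed class satisfying $(\mathrm H_k)$ with $k\ge k_0$. All the conclusions of Theorem \ref{thm:main} hold for such a class.
\end{theorem}

\noindent\textbf{Examples.}
\begin{itemize}
\item\textbf{One excluded minor.} The $K_t$-minor-free graphs satisfy $(\mathrm H_{t-2})$. More generally, $(\mathrm H_k)$ holds if we exclude a $(k+1)$-connected graph that can be made planar by deleting $k-2$ vertices. An instance is the complete join of $K_{k-2}$ with any $3$-connected planar graph.
\item\textbf{Arbitrary clique sums.} A proper minor-closed class that is stable under all clique sums satisfies $(\mathrm H_k)$, where $K_{k+1}$ is its largest complete graph.
\end{itemize}

\noindent\textbf{Combinatorial applications.}\quad In Section \ref{sec:appl} we deduce that, for $t\ge t_0$,
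\[
\mathbb E\big[\mathsf{Diam}(\mathsf C_n)\big]\sim c_{\rm tree}\,c_{\rm geo}\,\frac{2\sqrt{2\pi}}3\,\sqrt n ,
\]
and that the tree-width of $\mathsf C_n$ is of order $\sqrt{\log n}$ with high probability.

\bigskip
\noindent\textbf{Strategy of the proof and organization of the paper.}\quad We assume that $B''(R)<\infty$ and derive estimates that are incompatible with $R$ being the radius of convergence. Blocks are treated according to their tree-width.

Section \ref{sec:pieces} contains two counting arguments. The first builds long chains of cliques. It shows that a vertex of a planar region, together with everything that can be attached around it, has weight $O(1/k)$. The second bounds the third moment of the size of blocks of small tree-width, in the spirit of the tree-graph inequalities of Aizenman and Newman \cite{AN}.

The main work is to show that blocks with $n$ vertices and tree-width at least $\tau$ have total weight at most $n^{O(1)}e^{-c\tau^2}$. By the flat wall theorem \cite{RS13,KTW}, such a block has an essentially planar region with at least $c\tau^2$ vertices. A direct Peierls argument does not suffice, because the boundary of this region may be much larger than its interior, as in hyperbolic triangulations \cite{Cur}. In Section \ref{sec:flat} we contract the centre of the region to one vertex, the \emph{hub}. We prove that the hub can be replaced by any planar filling without leaving $\G$, and that the cyclic order around it can be read from the abstract graph. In Section \ref{sec:conv} we split the hub into a long path. Comparing the number of splittings with the number of paths in the resulting graph shows that long boundaries are exponentially unlikely, at a rate that is sufficient for the Peierls argument. Section \ref{sec:appl} contains the applications.

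\section{Pieces and tree-like decompositions}\label{sec:pieces}

From now on $\G$ satisfies $(\mathrm H_k)$ with $k\ge3$. The letters $c,C$ denote positive constants that depend only on $\G$ and may change from line to line. We have $R>0$ by \cite{NSTW}, and $R\le1$ because $\G$ contains all cycles. Sums over graphs with $n$ vertices run over the vertex set $\{1,\dots,n\}$. A \emph{$j$-fan} from a vertex $v$ to a set is a family of $j$ paths from $v$ to distinct vertices of the set, disjoint except at $v$.

\subsection{Pieces}

For $s\ge2$, an \emph{$s$-piece} is a graph with $s$ ordered, unlabelled, pairwise non-adjacent \emph{terminals} and a nonempty connected set of labelled \emph{inner vertices}. We require that each terminal has a neighbour, and that each inner vertex has a $2$-fan to the terminals. If we delete at least two vertices from a $2$-connected graph, then each component, with its neighbours as terminals, is a piece.

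A piece is \emph{closable} if adding a vertex joined to all terminals gives a graph of $\G$. This graph is $2$-connected, and the piece is recovered from the added vertex and an ordering of its neighbours. Hence
\begin{equation}\label{eq:piece}
\frac1{m!}\,\#\{\text{closable $s$-pieces with $m$ inner vertices}\}\le s!\,n\,b_n,\qquad n=m+s+1 .
\end{equation}
A piece is \emph{gluable} if $s\le k$ and turning its terminals into a clique gives a graph of $\G$. By (b), attaching gluable pieces to cliques of a graph of $\G$ produces a graph of $\G$. In particular gluable pieces are closable, by (a).

Let $p_s(x)$ be the exponential generating function of gluable $s$-pieces, with $p_s=0$ unless $2\le s\le k$. To \emph{decorate} a set $Q$ of vertices is to attach a set of gluable pieces with terminals $Q$. Decorations have generating function $\exp(p_{|Q|}(x))$.

\subsection{A chain of cliques}

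The following construction is related to the one used in \cite{BNS} to count graphs of bounded tree-width. It is arranged so that it can be decoded exactly, whatever the decorations.

\begin{proposition}\label{prop:chain}
We have $\displaystyle (k+1)\,2^{k-2}\,R\,\exp\Big(\sum_{s}\binom k{s-1}p_s(R)\Big)\le1$.
\end{proposition}

\begin{proof}
Start with an ordered $k$-clique $S_0$ and let $u_1$ be its first vertex. For $i=1,\dots,m$, do the following.
\begin{itemize}
\item Add a vertex $v_i$, joined to $u_i$ and to an arbitrary subset $N_i$ of $S_{i-1}\setminus\{u_i\}$.
\item Decorate each subset of $S_{i-1}\cup\{v_i\}$ that contains $v_i$.
\item Put $S_i=(S_{i-1}\setminus\{u_i\})\cup\{v_i\}$ and choose $u_{i+1}\in N_i\cup\{v_i\}$.
\end{itemize}
Finally add a vertex $z$ joined to $S_m$. There are $(k+1)2^{k-2}$ choices for $(N_i,u_{i+1})$, so one step has generating function
\[
\Lambda(x)=(k+1)2^{k-2}x\exp\Big(\sum_s\binom k{s-1}p_s(x)\Big).
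\]
The resulting graph $G$ lies in $\G$ by (a) and (b). The edges $u_iv_i$ and the edges at $z$ form a $k$-fan from $z$ to the clique $S_0$, which covers all the $v_i$. It follows that $G\in\B$.

Let $X$ be the component of $z$ in $G-S_{i-1}$. It consists of $v_i,\dots,v_m,z$ and the pieces added from step $i$ on. We claim that $u_iv_i$ is the only edge $uv$, with $u\in S_{i-1}$ and $v\in X\setminus\{z\}$, such that every path from $u$ to $z$ with interior in $X$ contains $v$.

The neighbours of $u_i$ in $X$ are $v_i$ and vertices of pieces added at step $i$. So $u_iv_i$ has the stated property, and the fan shows that no other edge at $u_i$ has it. Now let $u\in S_{i-1}\setminus\{u_i\}$. If $u\in S_m$, then $u$ is adjacent to $z$. Otherwise $u=u_j$ for some $j>i$, and then $u\in N_{j-1}$. So $u$ is adjacent to $v_{j-1}$ and $v_j$, which lie on different paths of the fan. In both cases no edge at $u$ has the property.

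Thus $G$, $S_0$ and $z$ determine all the pairs $(u_i,v_i)$, and hence the sets $N_i$ and the decorations. Allowing $k$ choices for $u_{m+1}$, we get for $x<R$
\[
x^{k+1}\sum_{m\ge0}\Lambda(x)^m\le k\sum_n n^{k+1}b_nx^n<\infty .
\]
So $\Lambda(x)<1$, and we let $x\uparrow R$.
\end{proof}

Given a set $A$ of $a\le k-3$ vertices, an \emph{$A$-decoration} of a set $Q$ disjoint from $A$ is a decoration of $Q\cup A'$ for every $A'\subset A$. Set
\[
\delta_a=R\,2^a\exp\Big(\sum_s\Big[\binom a{s-1}+3\binom a{s-2}+2\binom a{s-3}\Big]p_s(R)\Big).
\]
This is the weight of one new vertex with arbitrary edges to $A$, together with $A$-decorations of one vertex, three edges and two triangles. These are the numbers of edges and faces per vertex in a planar triangulation. The bracket is at most $\binom{a+3}{s-1}\le\binom k{s-1}$, so Proposition \ref{prop:chain} gives
\begin{equation}\label{eq:delta}
0<\delta_a\le\frac1{2(k+1)}\qquad(0\le a\le k-3).
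\end{equation}

\subsection{Tilted weights and blocks of small tree-width}\label{sec:tilt}

Until Section \ref{sec:end} we assume, for a contradiction, that $B''(R)<\infty$. Fix a small constant $\varepsilon\in(0,1]$. A \emph{tilt} is a function $\psi(n)=\exp(\lambda\min(n,\nu))$, with $\lambda\in[0,1]$ and $\nu\ge1$, such that
\[
\sum_n n^2b_nR^n\,(\psi(n)-1)\le\varepsilon .
\]
A structure with $n$ labelled vertices receives the weight $w=R^n\psi(n)/n!$, and the weight of a family is the sum of the weights of its members. The function $\psi$ is nondecreasing and satisfies $\psi(m+n)\le\psi(m)\psi(n)$. So the weight of a labelled product is at most the product of the weights, and the weight of a set construction is at most the exponential of the weight.

By \eqref{eq:piece}, gluable $s$-pieces have total weight at most $p_s(R)+s!R^{-s-1}\varepsilon$. We choose $\varepsilon$ so small that substituting these weights for the $p_s(R)$ at most doubles each $\delta_a$. \emph{No constant below depends on the tilt.}

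\begin{proposition}\label{prop:small}
For every tilt and every $\tau\ge2$, we have $\displaystyle\sum_{G\in\B,\ \tw(G)<\tau}|G|^3\,w(G)\le\tau^{C\tau}$.
\end{proposition}

\begin{proof}
The sum is the weight of such graphs $G$ with three marks placed on vertices. Take an edge-minimal chordal supergraph of $G$ whose cliques have at most $\tau$ vertices. Its maximal cliques are the bags of a tree decomposition. Choose a bag containing each mark, and let $W$ be the median of these three bags. Then no component of $G-W$ carries two marks.

By \cite[Theorem 3.15]{BT}, no component of $G-W$ is adjacent to all of $W$, and any two non-adjacent vertices of $W$ are adjacent to a common component. Let $X$ be a component, let $S$ be its neighbourhood, and pick $v\in W\setminus S$. The component of $v$ in $G-S$ is then adjacent to every vertex of $S$. Contracting it shows that $X$ is a closable piece. By \eqref{eq:piece}, closable $s$-pieces with at most one marked inner vertex have total weight at most $C\,s!\,R^{-s}$.

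There is a constant $D$ such that every graph of $\G$ has a vertex of degree at most $D$. Start with $J=G[W]$ and examine the components one by one. If the neighbourhood of a component is not a clique of $J$, add one of the missing edges to $J$ and call the component \emph{exceptional}. The graph $J$ remains a minor of $G$, so this happens at most $D\tau$ times. Call the marked components exceptional as well. Contracting the exceptional components and deleting the others gives a graph of $\G$ with at most $C\tau$ vertices. So the exceptional components have at most $C\tau$ terminals in total.

There are therefore at most $\tau^{C\tau}$ choices for $G[W]$, for $J$, for the neighbourhoods of the exceptional components, and for the vertices of $W$ or the components that carry the marks. The exceptional pieces contribute a weight of at most $\tau^{C\tau}$. The other components are attached to cliques of $J$. There are at most $2^D\tau$ such cliques, each of size at most $D+1$, so these components contribute at most $e^{C\tau}$.
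\end{proof}

\section{Flat regions}\label{sec:flat}

In this section $G\in\B$ has tree-width at least $\tau$, and $\tau$ exceeds a large constant. Fix $t$ with $K_t\notin\G$. The class $\G$ has finitely many minor-minimal non-members \cite{RS20}. So there is a constant $b$ such that every graph outside $\G$ contains a subdivision of a graph outside $\G$ with at most $b$ vertices. We call such a subdivision an \emph{obstruction}. We also fix an integer $d$, depending only on $\G$, which is as large as the proofs below require.

\subsection{Charts and tiles}

A \emph{chart} of a graph $H$ consists of a set $N$ of vertices called \emph{nodes}, a subset $\Omega\subset N$, and some components of $H-N$ called \emph{flaps}. Its \emph{torso} $\Pi$ is the graph on $N$ in which two nodes are adjacent if they are adjacent in $H$ or both adjacent to the same flap. We require the following.
\begin{itemize}
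\item[(F1)] Each flap has one, two or three neighbours, called its \emph{corners}. Every neighbour of a node outside $\Omega$ is a node or lies in a flap.
\item[(F2)] $\Pi$ is connected and is drawn in a closed disc, with $\Omega$ on the boundary.
\item[(F3)] If a flap has three corners, they bound an inner face of $\Pi$.
\item[(F4)] The corners of each flap are joined to $\Omega$ by disjoint paths of $H$.
\item[(F5)] If $u,v,v'$ are the corners of a flap, in any order, there is a path from $v$ to $v'$ through $u$ whose other vertices lie in flaps with these three corners.
\end{itemize}
In (F5) the flaps also contain a path from $v$ to $v'$ avoiding $u$, so they can be contracted onto their corners so as to create a triangle. We can therefore fix a contraction of all flap vertices onto corners which produces exactly $\Pi$.

We use two classical results. A graph of $\G$ with tree-width at least $\tau$ has a grid minor, and hence a wall, of side at least $c\tau$ \cite{DH}. The flat wall theorem \cite{KTW} concerns a $K_t$-minor-free graph $G$ with a wall of side $49152\,t^{24}(40t^2+r)$. It provides a set $A^*$ of at most $12288\,t^{24}$ vertices, a wall $W$ of side $r$ in $H=G-A^*$, and a separation $(V_1,V_2)$ of $H$ with the following properties. The wall lies in $V_2$. The set $\Omega=V_1\cap V_2$ lies on its outer cycle and contains its pegs (the vertices of degree two of the unsubdivided wall). Finally, $H[V_2]$ can be drawn in a disc with $\Omega$ on the boundary, after repeatedly replacing a part cut off from $\Omega$ by at most three vertices with a clique on these vertices.

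The next lemma produces disjoint sets of vertices, called \emph{tiles}, indexed by $\{-d,\dots,d\}^2$. The \emph{height} of a vertex in a tile is the supremum norm of the index, and \emph{ring $j$} is the set of vertices of height $j$. Property (ii) is the usual homogenization of a flat wall \cite{RS13,KTW}.

\begin{lemma}\label{lem:tiles}
There are sets $A\subset A^*\subset V(G)$ with $|A^*|\le C$, a chart of $H=G-A^*$, and tiles disjoint from $\Omega$, such that:
\begin{itemize}
\item[(i)] Each tile consists of a connected set of nodes of $\Pi$ and the flap vertices contracted onto them. Tiles that are neighbours in the grid are adjacent in $\Pi$. A vertex of height less than $d$ has all its $H$-neighbours in its own tile and the eight surrounding ones.
\item[(ii)] For every tile, the set of its neighbours in $A^*$ is $A$.
\item[(iii)] The central tile contains a set $Z_0$ of at least $c\tau^2$ nodes such that $\Pi[Z_0]$ is $2$-connected. It also contains three disjoint nested cycles that lie in one block $\Pi_0$ of $\Pi-Z_0$. Each of them has $Z_0$ inside, and all nodes not in the central tile outside.
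\item[(iv)] There is a set $Y$, with one node on each of these cycles, which is joined to $Z_0$ by three disjoint paths of $\Pi$. Moreover, $Z_0$ is joined to ring $d$ by four disjoint paths of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply the two results above with $r\ge c\tau$, and keep only the component of $H[V_2]$ that contains $W$. The vertices surviving the replacements form a set $N$ satisfying (F1) and (F2), the rest of this component being made of flaps. Take a minimal such set $N\supset\Omega$. Then no set of at most three nodes separates another node from $\Omega$ in $\Pi$. Otherwise a separated component could be turned into a flap, and replacing it by a clique on its neighbours would preserve the drawing. This gives (F3). It also gives (F4) by Menger's theorem, since disjoint induced paths of $\Pi$ lift to disjoint paths of $H$.

Suppose that (F5) fails for $u,v,v'$. By Menger's theorem there is then a single flap with these corners, and one of its vertices $x$ separates $u$ from $\{v,v'\}$ within it. Make $x$ a node, drawn in the face $uvv'$. The corners of each new flap lie in $\{x,u\}$ or in $\{x,v,v'\}$. Properties (F1)--(F3) persist, and so does (F4), by extending one of the old paths to $x$. Iterating, we obtain a chart.

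The union of a row and a column of $W$ is joined to the pegs by four disjoint paths, so it contains a node. The node sets of these unions are connected in $\Pi$ and pairwise touch. They cannot all be hit by fewer than $r$ nodes. They form a bramble, so $\tw(\Pi)\ge r-1$ and $\Pi$ has a grid minor of side at least $c\tau$.

Add a vertex $\infty$ outside the disc, joined to $\Omega$, and enlarge the branch sets of the grid until they partition $N\cup\{\infty\}$. Call them \emph{cells}, and put each flap vertex in the cell of the node onto which it is contracted. The grid has a unique embedding in the sphere, so a cell off the boundary of the grid touches only the eight cells around it. Take a square of cells of side at least $c\tau$, at distance at least two from the boundary of the grid and from $\infty$, with side divisible by $(2d+1)^{|A^*|+1}$. Cut it into $(2d+1)^2$ equal squares. If one of them has fewer neighbours in $A^*$ than the whole square, start again with that one. After at most $|A^*|$ restarts we obtain tiles satisfying (i) and (ii).

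The central tile is a square of cells of side at least $c\tau$. It contains a wall of $\Pi$ that follows these cells. Let $Z_0$ be the vertex set of a central subwall of half the side, take three concentric cycles of the wall around it, and choose $Y$ on three different columns leaving $Z_0$. Four columns of cells meeting $Z_0$ provide the last four paths.
\end{proof}

\begin{lemma}\label{lem:glue}
\begin{itemize}
\item[(i)] Every graph that can be made planar by deleting $|A|$ vertices belongs to $\G$. In particular $|A|\le k-3$.
\item[(ii)] Every flap that contains a vertex of height at most $d/2$, with its neighbours in $G$ as terminals, is a gluable piece.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Contracting the tiles gives a grid that is completely joined to $A$. Contracting one tile into each vertex of $A$ makes $A$ a clique. Every planar graph is a minor of a large grid \cite{RST}. Since $d$ is large, none of the finitely many minor-minimal non-members of $\G$ can be made planar by deleting $|A|$ vertices. This proves the first claim, and the second follows from (c).

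(ii) Let $S$ be the set of corners and $j=\lceil d/2\rceil+5$. Contract each tile of ring $j$. We claim that $S$ is then joined to ring $j$ by $|S|$ disjoint paths. Delete fewer than $|S|$ vertices. One of the paths in (F4), stopped on reaching ring $j-1$, is untouched. It meets the rings $j-3$, $j-2$ and $j-1$, and one of these is untouched too. That ring is still joined to ring $j$ along some column of tiles. The claim follows from Menger's theorem.

These disjoint paths avoid the flap. Contract them, and contract a cycle through the tiles of ring $j$ onto their ends. Then $S$ becomes a clique that is completely joined to $A$. Tiles of ring $d$ make $A$ a clique. So the flap together with a clique on $S\cup A$ is a minor of $G$, and $|S\cup A|\le k$.
\end{proof}

\subsection{The link of the centre}

The chart is not canonical. We now define a boundary for the centre that can be recognized without it. Call a vertex of $H-Z_0$ \emph{solid} if, after deleting any two other vertices, it is still joined to $Y$ in $H-Z_0$. The solid vertices are those of $Y$ and those with a $3$-fan to $Y$.

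A component of the non-solid vertices of $H-Z_0$ has at most two solid neighbours. Otherwise one of its vertices would have a $3$-fan to solid vertices, and would be solid. Call such a component a \emph{pocket} if it is adjacent to $Z_0$. Let $U$ be the union of $Z_0$ and the pockets. The \emph{link} $L$ is the set of neighbours of $U$ in $H-U$, and $\ell=|L|$. Let $F$ be the cycle bounding the face of $\Pi_0$ that contains $Z_0$.

\begin{lemma}\label{lem:link}
\begin{itemize}
\item[(i)] $L$ consists of nodes. A flap lies in $U$ if it has a corner in $U$, and is disjoint from $U$ otherwise. The set $U\cup L$ lies in the central tile.
\item[(ii)] $L$ lies on $F$ and $\ell\ge3$. We write $L=\{r_i:i\in\mathbb Z/\ell\mathbb Z\}$, in the order of $F$.
\item[(iii)] A pocket that meets $F$ meets it in the interior of one arc from $r_i$ to $r_{i+1}$, and its solid neighbours are $r_i$ and $r_{i+1}$. The nodes of any other pocket lie inside $F$. If a pocket has two solid neighbours, they are consecutive in $L$.
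\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a flap contains a solid vertex. Then it has three corners, and they are joined to $Y$ by disjoint paths of $H-Z_0$. These paths avoid all flaps with the same corners, so the corners are solid by (F5). Such a flap neither meets $U$ nor is adjacent to it. This gives the first two claims of (i).

A pocket that meets one of the three nested cycles has a solid neighbour on it, because the cycle meets $Y$. So every pocket misses one of the cycles, and all nodes of $U$ are strictly inside the outermost one. This proves (i).

Solid nodes have $3$-fans to $Y$ in $\Pi-Z_0$, or lie in $Y$, so they belong to $\Pi_0$. The cycle $F$ has at least two solid nodes. Otherwise it would lie in one non-solid component together with its at most two solid neighbours, and these neighbours would meet the three disjoint paths from $Z_0$ to $Y$.

A pocket that meets $\Pi_0$ must meet $F$, since it is adjacent to $Z_0$. It then contains the interior of an arc of $F$ between consecutive solid nodes, and these are its two solid neighbours. A pocket that has nodes but misses $\Pi_0$ lies inside $F$. It has at most one solid neighbour, because $\Pi_0$ is a block, and this neighbour is on $F$. Every remaining vertex of $L$ is adjacent to $Z_0$ in $\Pi$, so it is on $F$ as well. The three disjoint paths give $\ell\ge3$. Finally, a pocket without nodes is a flap with a corner in $Z_0$. If it has two solid corners, they span an edge of $F$ by (F3).
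\end{proof}

\subsection{Refilling the centre}

Place the nodes of $F-U$ in order on the boundary of a disc, and draw in this disc any plane graph on these nodes and some new ones. A \emph{refilling} of $G$ is obtained from $G-U$ by adding this plane graph, any edges between its vertices and $A$, and any $A$-decorations of its vertices, edges and triangles.

\begin{lemma}\label{lem:refill}
Every refilling of $G$ belongs to $\G$.
\end{lemma}

The proof is a variant of the irrelevant vertex technique \cite{RS13,BST}. It relies on the combing theorem of Golovach, Stamoulis and Thilikos \cite{GST}, which we use in the following form. For every $p$ there are integers $f$ and $g$ such that the following holds. Suppose that part of a graph is drawn in a closed annulus bounded by two of its cycles, and that the rest of the graph consists of an inner and an outer part, attached only to the respective cycles. Suppose that the annulus contains $2f+1$ disjoint nested cycles, including the two bounding ones, and $g$ disjoint paths (the \emph{rails}), each meeting each cycle in a nonempty path. Then any family of at most $p$ disjoint paths with ends outside the annulus can be rerouted, with the same ends, so that it uses only the rails in the closed annulus spanned by the three middle cycles.

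\begin{proof}
Let $G^+$ be a refilling. Regard the added pieces as flaps, and give height $0$ to all new vertices. Each part of $\Pi-U$ inside $F$ is attached to $\Pi_0$ by a single node. We can move these parts aside and insert the new disc in $F$. This gives a plane graph $\Pi^+$ that contains the torso of $G^+-A^*$ and agrees with $\Pi$ at positive heights.

Suppose that $G^+$ contains an obstruction $M$. Call \emph{essential} its branch vertices, its vertices in $A^*$, and their neighbours in $M$. Their number is bounded. Deleting the branch vertices and $A^*$ from $M$ leaves a bounded number $p$ of paths. Let $f,g$ be given by the combing theorem. Since $d$ is large, there is $i\in[d/4,d/3]$ such that no essential vertex has height within $f+5$ of $i$.

Contract onto their corners the flaps all of whose corners have height within $f+2$ of $i$. The obstruction survives, since it only crosses these flaps from corner to corner. Choose a cycle of $\Pi$ around each of the rings $i-f,\dots,i+f$. Choose $g$ rails along widely spaced columns of tiles on the top side. Apply the combing theorem in the graph with $A^*$ and the branch vertices removed. We get an obstruction that meets ring $i$ only by running along rails. Delete everything else in ring $i$, including all non-rail edges with an end there, and contract the part of the $j$-th rail in this ring to a vertex $v_j$. The resulting graph $G_1$ is not in $\G$.

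In $G_1$, delete the remaining flaps of height less than $i$, and add all edges of $\Pi^+$ between nodes of height less than $i$. Join these nodes to all of $A$, and make $A$ a clique. Call the result $G_2$. By Lemma \ref{lem:glue}, $G_1$ is a subgraph of a graph obtained by attaching gluable pieces to cliques of $G_2$. So $G_2\notin\G$, and $G_2$ contains an obstruction $M'$.

The nodes of height less than $i$, together with $v_1,\dots,v_g$, are drawn in a disc with the $v_j$ in order on the boundary. The part of $M'$ in this disc is a subdivision of a plane graph $Q$ of bounded size. Here we count among the vertices of $Q$ the $v_j$, the branch vertices, and the neighbours of $A$ in $M'$. The bound does not depend on $d$ or on the spacing of the rails.

Now return to the original graph $G$, whose tiles of height at most $i$ form a grid. If $d$ and the spacing are large enough, then $Q$ is a minor of this grid in such a way that the branch set of $v_j$ contains the tile of $v_j$, and $|A|$ tiles are unused. To see this, realize $Q$ as a minor of a grid with the $v_j$ on the top side, and stretch the columns. Every tile is adjacent to all of $A$, and the unused tiles make $A$ a clique. Outside ring $i$, the graph $G_2$ comes from $G$ by contractions, apart from the edges within $A$. So the graph of which $M'$ is a subdivision is a minor of $G$. This contradicts $G\in\G$.
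\end{proof}

\subsection{Contracting the centre}\label{sec:hub}

Let $Z$ be the vertex set of the block of $\Pi[U\cap N]$ that contains $Z_0$, and put $m=|Z|\ge c\tau^2$. The components of $H[U]-Z$ are called \emph{lumps}. A lump without nodes is a flap with corners in $Z\cup L$. A lump with nodes has exactly one neighbour in $Z$, because $Z$ is a block. Every lump lies in a pocket, so it has at most two neighbours in $L$, and they are consecutive.

The nodes of $U$, the edges of $\Pi$ at these nodes, and the faces of the flaps of $U$ can all be drawn inside a polygon with vertices $r_0,\dots,r_{\ell-1}$. Indeed, by Lemma \ref{lem:link}(iii), whatever lies outside $F$ belongs to a pocket that touches $F$ only along one arc, and it can be pressed against that arc.

\emph{Every lump is a gluable piece.} For flaps this is Lemma \ref{lem:glue}(ii). For any other lump, the drawing shows that its nodes, together with a clique on its neighbours in $H$, span a planar graph. The complete join of this graph with a clique on $A$ is in $\G$ by Lemma \ref{lem:glue}(i), and the flaps of the lump can then be attached.

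\medskip
\noindent\textbf{The map $T$.}\quad In the drawing, replace each lump by a clique on its neighbours in $H$, drawn as a face when there are three of them. Add the sides of the polygon, and merge parallel edges that bound a face. Call the edges between $Z$ and $L$ \emph{spokes}. Each $r_i$ has at least one, and we call these spokes \emph{original}. The graph $\Pi[Z]$ is bounded by a cycle, of length $h\le m$ say. Add further spokes until the annulus between this cycle and the polygon is triangulated, and call the resulting plane map $T$.

The map $T$ has $\ell+h$ spokes. Its annulus has $\ell$ triangles based on sides of the polygon and $h$ other triangles. Call $r_i$ \emph{split} if it has at least two spokes. There are at most $h$ split vertices.

Each lump, and each edge of $H$ from $Z$ to $Z\cup L$, sits at a \emph{place} of $T$: a vertex of $Z$, or an edge or triangular face with a vertex in $Z$. We call \emph{kept} the first spoke at each $r_i$ and the $\ell$ triangles based on the polygon. By Euler's formula, the other places are
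\begin{equation}\label{eq:places}
m\text{ vertices},\qquad\text{at most }3m\text{ edges},\qquad\text{at most }2m\text{ triangles}.
\end{equation}

\noindent\textbf{The hub graph.}\quad Delete from $G$ the edges between $Z$ and $A$, and the edges and lumps at places that are not kept. Identify all of $Z$ to one unlabelled vertex $z$. For each split vertex $r_i$, add the edge $zr_i$ and the four sides of the polygon nearest to $r_i$, when they are missing. Call the result $G_0$ and put $H_0=G_0-A^*$. The \emph{hub graph} of $G$ is $G_0$, marked with $A^*$, $A$, $Y$ and $z$. It carries no chart.

\begin{lemma}\label{lem:hub}
\begin{itemize}
\item[(i)] Defining solid vertices in $H_0-z$, instead of $H-Z_0$, gives the same set. The link $L$ is the neighbourhood of the component of $z$ in $H_0$ minus the solid vertices.
\item[(ii)] There is a cycle $F_0$ in $H_0-z$ that passes through all nodes of $F-U$ in order, and whose other vertices lie in flaps outside $U$ or in kept lumps.
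\end{itemize}
\end{lemma}

\begin{proof}
We first show that if a pocket $X$ has two solid neighbours $r_i,r_{i+1}$, then $X$ is a kept lump or $r_ir_{i+1}$ is an edge of $H_0$. If $X$ misses $Z$, it is a lump sitting on the triangle based at $r_ir_{i+1}$, so it is kept. Otherwise $r_i$ has an original spoke to some $v\in X\cap Z$. Suppose that $r_i$ is not split. Then the triangle based at $r_{i-1}r_i$ has apex $v$. Its spoke $vr_{i-1}$ is not original, since $r_{i-1}$ is not a neighbour of $X$. So $r_{i-1}$ is split. In either case $r_ir_{i+1}$ is an edge of $H_0$.

A fan from a solid vertex uses a pocket only as a connection between its two solid neighbours. So solid vertices remain solid. Non-solid vertices are still cut off from $Y$ by at most two vertices, because the edges added in $H_0-z$ join solid vertices. The component of $z$ in (i) consists of $z$ and the kept lumps. Each $r_i$ is adjacent to it, since either $r_i$ is split or all places containing $r_i$ are kept. This proves (i).

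For (ii), follow $F$. Where it runs through a pocket, or along an edge that comes from a flap of $U$, use the kept lump or the edge found above. Replace the other edges of $F$ that are not in $H$ by paths through flaps, using (F5) when two consecutive edges come from flaps with the same corners.
\end{proof}

\begin{lemma}\label{lem:unique}
The hub graph determines $L$ and its cyclic order, up to reversal.
\end{lemma}

\begin{proof}
The set $L$ and the kept lumps are determined by Lemma \ref{lem:hub}(i). Suppose that the same hub graph arises from $G$ and from $\widetilde G$, for some choices of charts and tiles. Let $F_0$ be the cycle that comes from $G$. In this proof, tiles, rings and heights are those of $\widetilde G$, with $z$ and the kept lumps at height $0$. The tiles of positive height are intact in $H_0$.

Suppose first that $F_0$ does not reach ring $d$. Consider the plane graph obtained from $\widetilde\Pi-\widetilde U$ by inserting a wheel with centre $z$, whose rim is $L$ in the order of $\widetilde G$. Replace the passages of $F_0$ through flaps and lumps of $\widetilde G$ by edges. We get a cycle of this plane graph that avoids $z$ and visits $L$ in the order of $G$. Such a cycle visits the neighbours of $z$ in the order of the edges around $z$. So the two orders agree up to reversal.

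Suppose now that $F_0$ reaches ring $d$. We derive a contradiction. Let $X$ be a flap or kept lump of $G$ that $F_0$ visits. It is disjoint from $L$ and has at most three neighbours in $H_0$. By Lemma \ref{lem:tiles}(iv) for $\widetilde G$, four disjoint paths of $H_0$ join $L$ to ring $d$, so $X$ contains no whole ring of positive height. Rings are connected, so $X$ has a neighbour in each such ring that it meets. Hence it meets at most three of them.

Let $\theta$ be a large constant. Following $F_0$ from $L$ to ring $d$, we therefore find nodes $u_1,\dots,u_{t(t-1)}$ of $F-U$, in this order, such that $u_j$ has height in $[j\theta,j\theta+4]$. Add the edges $u_{2j-1}u_{2j}$ to $G-U$. They are non-crossing chords of $F$, so the result is a refilling of $G$, and it lies in $\G$ by Lemma \ref{lem:refill}. It contains all tiles of $\widetilde G$ of positive height. Contracting them gives a grid without its centre, with $\binom t2$ extra edges. The $j$-th of these jumps from height about $(2j-1)\theta$ to height about $2j\theta$.

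Route $t$ disjoint paths outwards through this grid. As $\theta$ is large in terms of $t$, a band of $\theta/3$ rings is enough to move the paths to any well-spaced positions with the same cyclic order. So each extra edge can be used to lift one chosen path and set it down next to any other one. We then join these two paths along a ring. Doing this for every pair produces a $K_t$ minor, a contradiction.
\end{proof}

\section{Convergence towards the Brownian CRT}\label{sec:conv}

\subsection{Splitting the hub}

Let $\mathcal H(n,\ell,a)$ be the family of hub graphs with $|L|=\ell$ and $|A|=a$ that arise, up to relabelling, from blocks with $n$ vertices. Put $q=q_a=\lceil36\,\delta_a^{-2/3}\rceil$.

\begin{lemma}\label{lem:split}
For every tilt, $w(\mathcal H(n,\ell,a))\le Cn^C e^{-\ell/(2q)}$.
\end{lemma}

\begin{proof}
Write $\mathcal H=\mathcal H(n,\ell,a)$. For each member, fix a graph $G$ from which it arises and the corresponding numbering of $L$. We only use $A$-decorations whose size is at most a constant, chosen so that this restriction divides $\delta_a$ by at most $2$.

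\medskip
\noindent\emph{Construction.} Let $J=\lfloor(\ell-3)/(2q)\rfloor$. Choose integers $0=\alpha_0<\dots<\alpha_J$ and $\ell=\beta_0>\dots>\beta_J$ with steps of size at most $q$. There are $q^{2J}$ choices, and always $\alpha_J<\beta_J$. Give $z$ a label and call it $z_0$. For $j=1,\dots,J$, do the following.
\begin{itemize}
\item Add a vertex $z_j$. Move from $z_{j-1}$ to $z_j$ the edges and lumps on the spokes at $r_i$ for $\alpha_j<i<\beta_j$, and the lumps on the triangles based at $r_ir_{i+1}$ for $\alpha_j\le i<\beta_j$.
\item Add the missing edges of the triangles $z_{j-1}z_jr_{\alpha_j}$ and $z_{j-1}z_jr_{\beta_j}$.
\item Join $z_j$ to any subset of $A$. Choose $A$-decorations of $z_j$, of these two triangles, and of their three edges at $z_j$.
\end{itemize}
Finally, join $z_0$ to $r_0$ and $r_1$, and join every vertex of $A$ to $z_0$ and $r_0$. Call the result $G'$ and put $H'=G'-A^*$.

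The graph $G'$ is a refilling of $G$, so it lies in $\G$. It has at most $Cn$ vertices. The cycle $F_0$, the vertices $z_j$ and the set $A$ span a $2$-connected subgraph, and every other vertex has a $2$-fan to it. This is clear for lumps and new pieces. For a vertex of $G-U$, take a $2$-fan to $L\cup A$ in $G$, stopped on first reaching this set. So $G'\in\B$. As $\psi$ is nondecreasing, the constructions have total weight at least
\begin{equation}\label{eq:lower}
R\,w(\mathcal H)\,(q^2\delta_a/2)^J .
\end{equation}

\noindent\emph{Decoding when the path is known.} Suppose we know $G'$, $A^*$, $A$, $Y$ and the path $z_0\cdots z_J$. Deleting the path from $H'$ leaves $H_0-z$ together with new pieces, each attached to at most one vertex. So we can find the solid vertices and then $L$, as in Lemma \ref{lem:hub}(i). The pair $\{r_{\alpha_j},r_{\beta_j}\}$ is the set of common neighbours of $z_{j-1}$ and $z_j$ in $L$.

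Consider the components of $H'-L-\{z_0,\dots,z_J\}$ that are adjacent to the path. The new pieces are those with no neighbour in $L$, those with two neighbours on the path, and those whose neighbourhood is $\{z_j,r_{\alpha_j}\}$ or $\{z_j,r_{\beta_j}\}$ for some $j\ge1$. Removing them and contracting the path recovers the hub graph, up to the presence of $2J+C$ specified edges. The hub graph gives the numbering of $L$, and hence the $\alpha_j$ and $\beta_j$. So at most $C4^J$ constructions are compatible with these data.

\medskip
\noindent\emph{Finding the path.} Assume $J\ge2$, and specify the set $Y'=\{z_0,z_J,r_{\alpha_1},r_{\beta_1}\}$. Let $H^*$ be the subgraph of $H'$ induced by $Y'$ and the vertices that have a $4$-fan to $Y'$. It contains no vertex of a flap, a lump or a new piece. For $0<j<J$ it contains $z_j$: follow the path in both directions, and follow $F_0$ back from $r_{\alpha_j}$ and from $r_{\beta_j}$. Such a vertex $z_j$ has degree at most $\Delta=2q+4$ in $H^*$.

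By the separator theorem \cite{AST}, there is a constant $\omega$ such that from any graph of $\G$ we can delete a fraction at most $1/\Delta$ of the vertices and leave components with at most $\omega$ vertices. The constant $\omega$ does not depend on $d$, so we may assume $d>\omega$. The ball of radius $\omega$ around $z_j$ in $H^*$ then consists of old and new nodes of the refilling, so it is planar.

Let $\Gamma$ be the subgraph of $H^*$ induced by the vertices of degree at most $\Delta$ whose ball of radius $\omega$ is planar. It is determined by $H'$ and $Y'$, and it contains $z_1,\dots,z_{J-1}$. Its connected subgraphs with at most $\omega$ vertices are planar. By the choice of $\omega$, every subgraph of $\Gamma$ with $v$ vertices has at most $3v+v$ edges. So $\Gamma$ has an orientation with outdegrees at most $4$. The matrix $O$ of this orientation has row sums at most $4$ and column sums at most $\Delta$. As in \cite{Hay,DM}, the adjacency matrix $O+O^{\mathsf T}$ therefore has norm at most $4\sqrt\Delta$. So there are at most $|G'|(4\sqrt\Delta)^J$ possibilities for $z_1,\dots,z_{J-1}$.

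\medskip
\noindent\emph{Conclusion.} Each graph $G'$ comes from at most $Cn^C(16\sqrt\Delta)^J$ constructions. This also holds when $J\le1$. Since $w(\B)\le C$, comparison with \eqref{eq:lower} gives
\[
w(\mathcal H)\le Cn^C\Big(\frac{32\sqrt\Delta}{q^2\delta_a}\Big)^J\le Cn^Ce^{-J}.
\]
Here we used $\Delta\le6q$ and $q^{3/2}\delta_a\ge216>32\sqrt6\,e$. Finally $J\ge\ell/(2q)-2$.
\end{proof}

\subsection{Blocks of large tree-width}

\begin{proposition}\label{prop:large}
There is an absolute constant $k_0$ such that, if $k\ge k_0$, then for every tilt and all $n$ and $\tau$,
\[
w\big(\{G\in\B:\ |G|=n,\ \tw(G)\ge\tau\}\big)\le Cn^Ce^{-c\tau^2}.
\]
\end{proposition}

\begin{proof}
We may assume that $\tau$ is large. Apply Section \ref{sec:flat} to each such $G$, and fix the values of $a=|A|$, $\ell$ and $m$. The graph $G$ is determined by the following data.
\begin{itemize}
\item Its hub graph, and the numbering of $L$. By Lemma \ref{lem:unique}, there are at most $2n$ choices for the numbering.
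\item The map $T$, with labels on $Z$. The rooted plane graph $\Pi[Z]$ has at most $3m$ edges, and there are at most $12^e$ rooted planar maps with $e$ edges \cite{Tut}. The annulus is described by the order of its two kinds of triangles, for which there are at most $\binom{\ell+h}h\le\binom{\ell+m}m$ choices.
\item The presence in $G$ of the edges at places that are not kept, and of the edges added around split vertices. This takes at most $8m$ bits.
\item The edges between $Z$ and $A$, for which there are $2^{am}$ choices.
\item The deleted lumps. They are gluable, so they form $A$-decorations of the places listed in \eqref{eq:places}.
\end{itemize}
Indeed, the place of a kept edge or lump is determined by its neighbours in $L$, and $T$ then gives the vertex of $Z$ to which it was attached.

By the definition of $\delta_a$, the choice of $\varepsilon$, and the bound $\psi(m)\le e^m$, the last four items have total weight at most $\binom{\ell+m}m(C_0\delta_a)^m$. Here $C_0$ is an \emph{absolute} constant. Next,
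\[
\sum_{\ell\ge0}\binom{\ell+m}me^{-\ell/(2q)}=\big(1-e^{-1/(2q)}\big)^{-m-1}\le(4q)^{m+1}.
\]
By Lemma \ref{lem:split}, the weight to be bounded is therefore at most
\[
Cn^C\sum_{a\le k-3}\ \sum_{m\ge c\tau^2}(4C_0\,q_a\delta_a)^m .
\]
By \eqref{eq:delta}, we have $q_a\delta_a\le37\,\delta_a^{1/3}\le37\,k^{-1/3}$. So $4C_0q_a\delta_a\le1/2$ as soon as $k$ exceeds an absolute constant.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:gen}}\label{sec:end}

Let $k\ge k_0$, and keep the assumption $B''(R)<\infty$. For $M\ge1$, apply Propositions \ref{prop:small} and \ref{prop:large} with $\tau=2+\lceil(\log M)^{2/3}\rceil$. For every tilt we get
\begin{equation}\label{eq:ui}
\sum_{M\le n<2M}n^2b_nR^n\psi(n)\le\frac{\tau^{C\tau}}M+CM^Ce^{-c\tau^2}\le\frac C{\sqrt M}.
\end{equation}
For each $\nu\ge1$, there is a unique $\lambda_\nu>0$ such that $\psi_\nu(n)=\exp(\lambda_\nu\min(n,\nu))$ satisfies
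\begin{equation}\label{eq:eps}
\sum_n n^2b_nR^n(\psi_\nu(n)-1)=\varepsilon .
\end{equation}
The series $B$ diverges at $Re^\lambda$ for every $\lambda>0$, so $\lambda_\nu\to0$ as $\nu\to\infty$. In particular $\psi_\nu$ is a tilt for large $\nu$. Each term of \eqref{eq:eps} tends to $0$. Summing \eqref{eq:ui} over dyadic values of $M$ shows that the tails of the series are small uniformly in $\nu$. So the left-hand side of \eqref{eq:eps} tends to $0$, a contradiction. We conclude that $B''(R)=\infty$.

The function $xB''(x)$ thus increases from $0$ to $\infty$ on $[0,R)$, and equals $1$ at some $y<R$. By (b), a graph is in $\G$ if and only if all its blocks are. So $\G$ is subcritical. It is aperiodic because the single edge is a block.

For any such class, the main theorem of \cite{PSW} states that $\sigma(2c_{\rm geo}\sqrt n)^{-1}\cdot\mathsf C_n$ converges in distribution to $\Te$ for the Gromov--Hausdorff topology. By \cite{DFKKR}, the numbers of connected graphs and of all graphs of the class are each asymptotic to a positive constant times $n^{-5/2}(e^{B'(y)}/y)^nn!$. This proves Theorem \ref{thm:gen}. Theorem \ref{thm:main} is the case $k=t-2$, with $t_0=k_0+2$. \qed

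\section{Applications}\label{sec:appl}

In this section $t\ge t_0$, and $\mathsf C_n$ is the uniform connected $K_t$-minor-free graph.

\subsection{Moments of the diameter}

For subcritical classes, \cite{PSW} also gives $\mathbb P(\mathsf{Diam}(\mathsf C_n)\ge x)\le Ce^{-cx^2/n}$. Together with Theorem \ref{thm:main}, this yields for every $p>0$
\[
\mathbb E\big[\mathsf{Diam}(\mathsf C_n)^p\big]\sim(c_{\rm tree}\,c_{\rm geo})^p\;\mathbb E\big[\mathsf{Diam}(\Te)^p\big]\;n^{p/2}.
\]
The formula in the Introduction follows from $\mathbb E[\mathsf{Diam}(\Te)]=2\sqrt{2\pi}/3$.

\subsection{Blocks and tree-width}

\begin{proposition}
With probability tending to $1$, all blocks of $\mathsf C_n$ have at most $C\log n$ vertices, and $c\sqrt{\log n}\le\tw(\mathsf C_n)\le C\sqrt{\log n}$.
\end{proposition}

\begin{proof}
By \cite{PSW}, $\mathsf C_n$ can be built from a critical Galton--Watson tree conditioned on having $n$ vertices, by placing a family of blocks on each vertex and its children. The offspring generating function is $s\mapsto\exp(B'(ys)-B'(y))$. By the cycle lemma, the $n$ families are distributed, up to order, as independent Boltzmann families of parameter $y$ conditioned on an event of probability of order $n^{-1/2}$.

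Since $y<R$, the size of a family has an exponential tail. This bounds the blocks. The upper bound on the tree-width follows from \cite{DH}. A family contains the $j\times j$ grid as a block with probability at least $e^{-Cj^2}$, and this is at least $n^{-1/2}$ for $j=\lfloor c\sqrt{\log n}\rfloor$. So the probability that no family contains this grid is at most $C\sqrt n\,e^{-\sqrt n}$.
\end{proof}

\subsection{Extensions}

The assumption that $k$ is large is used only in the last line of the proof of Proposition \ref{prop:large}, which needs $\delta_a$ to be below an absolute constant. Reaching small values of $t$ would require much sharper forms of Proposition \ref{prop:chain} and of the estimates of Section \ref{sec:conv}. It is natural to ask whether Theorem \ref{thm:main} holds for all $t\ge6$, and whether it holds for unlabelled graphs.

\end{document}
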